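\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cF}{{\cal F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\begin{document}
\title{Open and closed gaps of one-dimensional quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The gap labelling theorem lists the values that the integrated density of states may take in a spectral gap. We study which of them occur for finitely valued potentials. For every irrational rotation number and every locally constant, aperiodic sampling function on a Sturmian or quasi-Sturmian subshift, all but finitely many occur. For Sturmian potentials with rotation number of bounded density, the gap lengths obey polynomial lower bounds at every coupling. We then show that such completeness is exceptional. A dense set of the predicted gaps is closed for all circle map potentials outside a countable family of interval lengths, for every primitive substitution whose inflation factor is neither Pisot nor Salem, and for almost every interval exchange of genus at least two. Under two structural hypotheses, openness of all but finitely many gaps characterizes the quasi-Sturmian subshifts.
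\end{abstract}

\section{Introduction}
Let $\Omega$ be an aperiodic, strictly ergodic subshift over a finite alphabet, with shift $T$ and invariant measure $\mu$. Given a locally constant $f:\Omega\to\RR$, we consider the operators
\begin{equation}
H_\omega u(n)=u(n+1)+u(n-1)+V_\omega(n)u(n),\qquad V_\omega(n)=f(T^n\omega),
\end{equation}
on $l^2(\ZZ)$. The basic examples are the circle map potentials
\begin{equation}\label{circle}
V(n)=\lambda\,\chi_{[0,\beta)}(n\alpha+\theta \bmod 1),
\end{equation}
with $\lambda\neq0$, $\alpha,\beta\in(0,1)$ and $\alpha$ irrational. The choice $\beta=\alpha$ gives the Sturmian potentials. An aperiodic subshift is called quasi-Sturmian if it is generated by the image of a Sturmian sequence under a non-erasing morphism. Equivalently, it is minimal and has $n+{\rm const}$ words of each large length $n$ \cite{cas,dl4}.

The spectrum $\Sigma$ does not depend on $\omega$. The integrated density of states $N$ is continuous and nondecreasing, and $\Sigma$ is its set of points of increase. By the gap labelling theorem \cite{bbg2,j}, the values of $N$ outside $\Sigma$ lie in
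$$\cF=\Big\{\int c\,d\mu\;:\;c\in C(\Omega,\ZZ)\Big\}.$$
We call each $\ell\in\cF\cap(0,1)$ a {\it label}. It is {\it open} if $N^{-1}(\ell)$ has positive length, and {\it closed} otherwise. To decide whether all labels are open is the Dry Ten Martini Problem for the family $(H_\omega)$.

For Sturmian potentials the answer is yes. This was shown by Raymond for $\lambda>4$ \cite{r}, by Damanik, Gorodetski and Yessen for the golden mean \cite{dgy} (see \cite{dg,mei} for small coupling), and in general by Band, Beckus and Loewy \cite{bbl}. The last proof rests on a detailed study of the bands of the periodic approximants for this particular sampling function; see also \cite{bbl2}. All labels are open for the period doubling potential \cite{bbg1}, and for generic continuous sampling functions over a large class of strictly ergodic systems \cite{abd}. Closed labels are known for the Thue--Morse potential \cite{b} and, without minimality, for full shifts \cite{def}.

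We first treat all quasi-Sturmian subshifts and all locally constant sampling functions.

\begin{theorem}\label{open}
Let $\Omega$ be quasi-Sturmian and suppose that the $V_\omega$ are not periodic. Then there is a nonzero polynomial $I_f$ such that every closed label equals $N(E)$ for a real zero $E$ of $I_f$. In particular, only finitely many labels are closed.
\end{theorem}
The polynomial $I_f$ is the Fricke--Vogt invariant, and closed labels do occur at its zeros. For Sturmian potentials $I_f\equiv\lambda^2$, so we obtain a short independent proof that all their gaps are open. The argument is quantitative. Write $\alpha=[a_1,a_2,\ldots]$, and recall that $\alpha$ has bounded density if $a_1+\dots+a_n=O(n)$.

\begin{theorem}\label{size}
Consider Sturmian potentials with $\lambda\neq0$ and $\alpha$ of bounded density. There are $c,\kappa>0$ such that, for all integers $m\neq0$, the gap with label $m\alpha \bmod 1$ has length at least $c|m|^{-\kappa}$.
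\end{theorem}

Our remaining results go in the opposite direction. The first is a converse to Theorem \ref{open}. It uses two hypotheses.
\begin{itemize}
\item[(A)] $\Omega$ contains two distinct sequences that differ at finitely many sites.
\item[(B)] Every $c\in C(\Omega,\ZZ)$ of mean zero has the form $h\circ T-h$ with $h\in C(\Omega,\ZZ)$.
\end{itemize}
Every coding of an irrational rotation by finitely many intervals satisfies (A), and it satisfies (B) if the orbits of the endpoints are in general position.

\begin{theorem}\label{char}
Under {\rm (A)} and {\rm (B)}, the following are equivalent.
\begin{itemize}
\item[{\rm (i)}] For some locally constant $f$, all but finitely many labels are open.
\item[{\rm (ii)}] This is so for every locally constant $f$ with nonperiodic potentials.
\item[{\rm (iii)}] $\Omega$ is quasi-Sturmian.
\end{itemize}
\end{theorem}
The period doubling subshift shows that (B) cannot be dropped. For the potentials (\ref{circle}), where $\cF=\ZZ+\alpha\ZZ+\beta\ZZ$, we can be more precise.

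\begin{theorem}\label{circ}
Consider {\rm (\ref{circle})} with $\lambda>0$. If $\beta\in\ZZ+\alpha\ZZ$, only finitely many labels are closed. Otherwise every open label lies in $\ZZ+\alpha\ZZ$ or in $\ZZ+\alpha\ZZ-\beta$. Hence, if $2\beta\notin\ZZ+\alpha\ZZ$, all labels in $\ZZ+\alpha\ZZ+\beta$ are closed.
\end{theorem}

A different obstruction appears when the subshift has large fluctuations.

\begin{theorem}\label{expand}
{\rm (a)} Let $\Omega$ come from a primitive substitution with Perron eigenvalue $\vartheta$, so that $\cF\subset\QQ(\vartheta)$. Suppose that $\iota:\QQ(\vartheta)\to\CC$ is an embedding with $\iota(\vartheta)\neq\vartheta$ and $|\iota(\vartheta)|>1$. Then for every locally constant $f$ there is a continuous $\Psi:[0,1]\to\CC$ such that all open labels satisfy
$$\iota(\ell)=\Psi(\ell).$$
The closed labels are dense in $[0,1]$.\\
{\rm (b)} Fix an irreducible permutation of $d$ symbols of genus $g\geq2$. For almost every length vector $p$, let $\Omega$ be the natural coding of the interval exchange, so that $\cF=\{\langle k,p\rangle:k\in\ZZ^d\}$. Then for every locally constant $f$, the number of open labels with $|k|\leq R$ is $O(R^{d-g})$, whereas the number of all such labels has order $R^{d-1}$. The closed labels are dense in $[0,1]$.
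\end{theorem}

These results do not decide the case of (\ref{circle}) in which $\beta$ has order two modulo $\ZZ+\alpha\ZZ$. Nor do they decide Pisot examples on three or more letters, such as the Tribonacci substitution.

Our method has three parts.
\begin{itemize}
\item Lift the transfer matrices to maps of the real line, and normalize them so that the given label corresponds to rotation number zero.
\item Partition the potential into standard words, as in the work of Damanik and Lenz \cite{dl1,dl2}. At a closed label, consecutive words must push in opposite directions. This forces a Euclidean algorithm that never stops, which is impossible unless the invariant vanishes.
\item To find closed labels, attach an integer cocycle to each gap and bound it by comparing eigenvalue counts.
\end{itemize}
The criterion in Lemma \ref{oneside} is familiar from mode-locking for forced circle maps \cite{bj}. The descent in Proposition \ref{key} is in the spirit of trace reduction for the punctured torus \cite{gol}. Lemma \ref{shift} is a form of the bound on Krein's spectral shift, and the limits in the proof of Theorem \ref{expand} are modelled on the finitely additive measures of Bufetov \cite{buf}.

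Section \ref{prelim} collects notation and known facts. Section \ref{pairs} contains the main tool. Theorems \ref{open} and \ref{size} are proved in Section \ref{opengaps}, and the other theorems in Section \ref{closedgaps}.

\section{Preliminaries}\label{prelim}
The standard words of $\alpha$ are
\begin{equation}\label{standard}
s_0=0,\qquad s_1=0^{a_1-1}1,\qquad s_{j+1}=s_j^{a_{j+1}}s_{j-1}\quad(j\geq1).
\end{equation}
For $j\geq1$, $s_j$ is a prefix of $s_{j+1}$. The limit $c_\alpha=\lim s_j$ is a one-sided Sturmian sequence. By (\ref{standard}), it is a concatenation of copies of $s_j$ and $s_{j+1}$ for every $j\geq 0$.

For a word $w=w_1\ldots w_n$ of real numbers, put
$$M(E,w)=A(E-w_n)\cdots A(E-w_1),\qquad A(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.$$

\begin{prop}\label{poly}{\rm \cite{dl2}, based on \cite{irt}.}
For Sturmian potentials with $\alpha$ of bounded density, there are $C,\nu>0$ such that $\|M(E,w)\|\leq C|w|^\nu$ for all $E\in\Sigma$ and all subwords $w$ of the potentials.
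\end{prop}

Identify $x\in\RR/\ZZ$ with the line through $(\cos\pi x,-\sin\pi x)$. Let $G$ be the group of all lifts to $\RR$ of the circle maps induced by ${\rm SL}(2,\RR)$. It is the universal cover of ${\rm SL}(2,\RR)$, so each $g\in G$ has a matrix, and the translation by $1$ has matrix $-{\rm Id}$. We write $\tr g$ and $\|g\|$ for the trace and norm of this matrix. The map $x\mapsto g(x)+s$ belongs to $G$ and is denoted by $g+s$. Inequalities between elements of $G$ are pointwise. The translation number is $\tau(g)=\lim_n (g^n(x)-x)/n$.

\begin{prop}\label{group}
Let $g,h\in G$.
\begin{itemize}
\item[{\rm (i)}] $\tau$ is continuous, $\tau(g^k)=k\tau(g)$ for $k\in\ZZ$, and $g\leq h$ implies $\tau(g)\leq\tau(h)$. The map $g$ has Lipschitz constant $\|g\|^2$.
\item[{\rm (ii)}] If $|\tr g|\leq2$, then $\tr g=2\cos\pi\tau(g)$. Otherwise $\tau(g)$ is an integer, $\tr g$ has sign $(-1)^{\tau(g)}$, and $g(x)-x-\tau(g)$ takes both signs.
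\item[{\rm (iii)}] For $0\leq s\leq1$ we have $\tau(g+s)\leq\tau(g)+C(\|g\|s)^{1/2}$, with an absolute constant $C$.
\end{itemize}
\end{prop}
{\it Proof.} Parts (i) and (ii) are standard \cite{gh}. By (ii), $\cos\pi\tau(g)$ is the truncation of $\frac12\tr g$ to $[-1,1]$. Thus $\cos\pi\tau(g+s')$ varies by $O(\|g\|s)$ for $0\leq s'\leq s$. Since $\tau(g+s')$ is continuous in $s'$, (iii) follows.\hfill$\Box$\\[0.3cm]
For matrices $g,h$ of determinant one, or their lifts, set $I(g,h)=\tr(ghg^{-1}h^{-1})-2$. Fricke's identities read
\begin{equation}\label{fricke}
I(g,h)=-\det(gh-hg)=X^2+Y^2+Z^2-XYZ-4,
\end{equation}
where $X=\tr g$, $Y=\tr h$, $Z=\tr gh$ and the determinant refers to the matrices. The value $I(g,h)$ does not change if we exchange $g$ and $h$, invert one of them, multiply one by the other, or add integers to the lifts.

Let $\gamma(t)\in G$ be the translation by $1/2$, followed by the lift of $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ that fixes the integers. Its matrix is $-A(t)$, and
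\begin{equation}\label{gamma}
0\leq\partial_t\gamma(t)(x)\leq1/\pi,\qquad |\gamma(t)(x)-\gamma(t')(x)|<1 .
\end{equation}
Put $g(E,w)=\gamma(E-w_n)\cdots\gamma(E-w_1)$. Let $N(E,w)$ count the eigenvalues $\leq E$ of the $n\times n$ Jacobi matrix with diagonal $w$. Oscillation theory and eigenvalue interlacing give the next statement.

\begin{prop}\label{osc}{\rm \cite{df,ds}}
With an absolute constant $C$,
$$|g(E,w)(x)-x-N(E,w)|\leq C,\qquad |N(E,ww')-N(E,w)-N(E,w')|\leq C.$$
Changing one entry of $w$ changes $N(E,w)$ by at most one. Moreover, $N(E,w)/|w|\to N(E)$ as $|w|\to\infty$ through subwords of the potentials.
\end{prop}

\section{Pairs of blocks}\label{pairs}
In this section $C$ denotes absolute constants. We begin with a way to bound $N$ from one side.

\begin{lemma}\label{oneside}
Suppose that some $V_\omega(1)V_\omega(2)\ldots$ is a concatenation of copies of two words $u,u'$. Give these blocks integer weights $k,k'$, and assume that the weight per unit length tends to $\ell$. If there is an $x$ with
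$$g(E,u)(x)-k\geq x\quad\mbox{and}\quad g(E,u')(x)-k'\geq x,$$
then $N(E)\geq\ell$. The same holds with all three inequalities reversed.
\end{lemma}
{\it Proof.} The two maps $g(E,u)-k$ and $g(E,u')-k'$ send $[x,\infty)$ into itself, and integer translations are central in $G$. So for each prefix $w$ made of whole blocks, $g(E,w)(x)-x$ is at least the weight of $w$. Now use Proposition \ref{osc}.\hfill$\Box$

\begin{lemma}\label{small}
Let $g,h\in G$ have norm at most $Q$, and let $0<\epsilon<1$. Suppose that either $|g(x)-x|,|h(x)-x|\leq\epsilon$ at some point $x$, or $|g(x)-x|\leq\epsilon$ at all points. Then $|I(g,h)|\leq CQ^4\epsilon$.
\end{lemma}
{\it Proof.} In the first case, take an orthonormal basis whose first vector lies on the line $x$. The lower left entries of both matrices are $O(Q\epsilon)$. The polynomial $\det(gh-hg)$ has degree four and vanishes when these entries do, so (\ref{fricke}) gives the bound. In the second case the matrix of $g$ is ${\rm Id}+O(Q\epsilon)$, and (\ref{fricke}) applies again.\hfill$\Box$\\[0.3cm]
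The following proposition says that a noncommuting pair cannot keep pushing in opposite directions under the recursion (\ref{standard}).

\begin{prop}\label{key}
There is an absolute constant $c>0$ with the following property. Let $J\geq2$, and let $g_0,\ldots,g_{J+1}\in G$ satisfy
$$g_{j+1}=g_{j-1}g_j^{b_j}\qquad(1\leq j\leq J)$$
with integers $b_j\geq1$. Let $Q\geq2$ be an upper bound for all $b_j$ and all $\|g_j\|$. Put
$$I=\min\{1,|I(g_0,g_1)|\},\qquad t=\max\{|\tau(g_0)|,|\tau(g_1)|\},\qquad \epsilon=cIQ^{-6},$$
and assume that $I>0$ and $t^2\leq cI2^J$. Then there are $j\leq J$ and $x\in\RR$ such that $g_j(x)-x$ and $g_{j+1}(x)-x$ are both greater than $\epsilon$ or both less than $-\epsilon$.
\end{prop}
{\it Proof.} Suppose not. Then for $0\leq j\leq J$,
\begin{equation}\label{opposite}
\min\{g_j,g_{j+1}\}\leq\id+\epsilon,\qquad\max\{g_j,g_{j+1}\}\geq\id-\epsilon .
\end{equation}
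Note that $I(g_j,g_{j+1})=I(g_0,g_1)$ for all these $j$.

{\it Step 1. The directions alternate.} If $g_j(x)=g_{j+1}(x)$ at some point, then by (\ref{opposite}) both maps move $x$ by at most $\epsilon$. For small $c$ this contradicts Lemma \ref{small}. Hence one of the two maps is everywhere larger than the other. The larger one is $\geq\id-\epsilon$ and the smaller one is $\leq\id+\epsilon$. By Lemma \ref{small} again, no $g_j$ satisfies both of these inequalities. So they hold alternately in $j$.

Put $W_j=g_j$ in the first case and $W_j=g_j^{-1}$ in the second. Then $W_j\geq\id-\epsilon$ for $0\leq j\leq J+1$, and the recursion becomes
$$W_{j-1}=W_{j+1}W_j^{b_j}\qquad\mbox{or}\qquad W_{j-1}=W_j^{b_j}W_{j+1}.$$

{\it Step 2. The translation numbers decay.} Let $P_j$ be $W_{j+1}W_j$ or $W_jW_{j+1}$, in the same order as above. We have $W_j^{b_j}\geq W_j-Q\epsilon$, and each $W_i$ is increasing with Lipschitz constant $Q^2$. Therefore, for $1\leq j\leq J$,
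\begin{equation}\label{order}
W_{j-1}\geq P_j-Q^3\epsilon,\qquad P_j\geq\max\{W_j,W_{j+1}\}-Q^2\epsilon .
\end{equation}
In particular $W_j\geq W_{j+1}-2Q^3\epsilon$ for $j\leq J-1$. Substituting this into $P_j$ gives
$$W_{j-1}\geq W_{j+1}^2-3Q^5\epsilon\qquad(1\leq j\leq J-1).$$
By Proposition \ref{group}, $\tau(W_{j-1})\geq2\tau(W_{j+1})-\eta$ with $\eta=C(Q^6\epsilon)^{1/2}$. Thus $\tau(W_{j+1})-\eta\leq\frac12(\tau(W_{j-1})-\eta)$, and so
$$\tau(W_{J-1})\leq\eta+2^{1-J/2}t\leq C(cI)^{1/2}.$$

{\it Step 3. The traces approach $2$.} Let $W$ be one of $W_J$, $W_{J+1}$, $P_J$. By (\ref{order}),
$$\id\leq W+2\epsilon\leq W_{J-1}+3Q^3\epsilon .$$
Hence $0\leq\tau(W+2\epsilon)\leq C(cI)^{1/2}<1$. As $W+2\epsilon$ moves no point backwards, Proposition \ref{group}(ii) shows that its trace equals $2\cos\pi\tau(W+2\epsilon)$. Since $\|W\|\leq Q^2$, we get
$$|\tr W-2|\leq CcI+CQ^2\epsilon\leq C'cI .$$
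The last expression in (\ref{fricke}) vanishes at $X=Y=Z=2$. It follows that
$$I\leq|I(W_J,W_{J+1})|\leq C''cI,$$
which is false for small $c$.\hfill$\Box$

\section{Open gaps}\label{opengaps}
Let $\Omega$ be generated by $S(c_\alpha)$, where $S$ is a non-erasing morphism. Composing $f$ with a power of $T$ only translates the potentials. We may therefore assume that $f$ depends on the coordinates $0,\ldots,r$.

In the partition of $S(c_\alpha)$ into blocks $S(s_j)$ and $S(s_{j+1})$, with $j\geq1$, every block is followed by $S(s_j)$. So, for $j$ at least some $j_0$, the values of $f$ along a block depend only on its type. Let $u_j$ be the word of values along $S(s_j)$. Then the corresponding one-sided potential is a concatenation of copies of $u_j$ and $u_{j+1}$ for each $j\geq j_0$, and
\begin{equation}\label{blocks}
u_{j+1}=u_j^{a_{j+1}}u_{j-1}\qquad(j>j_0).
\end{equation}
Consequently the polynomial
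$$I_f(E)=I\big(M(E,u_j),M(E,u_{j+1})\big)$$
does not depend on $j\geq j_0$. For Sturmian potentials we may take $j_0=0$, and (\ref{fricke}) gives $I_f\equiv\lambda^2$.

\begin{lemma}\label{nonzero}
If the potentials are not periodic, then $I_f$ is not the zero polynomial.
\end{lemma}
{\it Proof.} Write $u=u_{j_0}$ and $u'=u_{j_0+1}$. If $I_f\equiv0$, then $M(E,u)$ and $M(E,u')$ have a common eigenvector for every $E$. For large $E$ both matrices are hyperbolic, with expanding lines near the first axis and contracting lines near the second. So their expanding lines, or their contracting lines, agree on a set of energies with a finite accumulation point.

The contracting line of $M(E,u)$ is given by the Weyl function of the half-line potential $uuu\ldots$, and the expanding line by that of $\ldots uuu$. Weyl functions are analytic and determine the potential. Hence $uuu\ldots=u'u'u'\ldots$ or $\ldots uuu=\ldots u'u'u'$. In both cases $u$ and $u'$ are powers of one word, and the potentials are periodic.\hfill$\Box$\\[0.3cm]
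{\it Proof of Theorem \ref{open}.} Let $\ell=\int c\,d\mu$ be a label, and choose $E_0$ with $N(E_0)=\ell$. We show that $\ell$ is open if $I_f(E_0)\neq0$.

Apply the preceding discussion to $c$ as well. For $j$ at least some $j_1\geq j_0$, the sum $k_j$ of $c$ along a block $S(s_j)$ is well defined. These integers satisfy $k_{j+1}=a_{j+1}k_j+k_{j-1}$, and the weight per unit length tends to $\ell$. Put
\begin{equation}\label{twist}
g_j(E)=g(E,u_j)-k_j .
\end{equation}
By (\ref{blocks}), $g_{j+1}=g_{j-1}g_j^{a_{j+1}}$. Also $I(g_j(E_0),g_{j+1}(E_0))=I_f(E_0)\neq0$.

Apply Proposition \ref{key} to $g_{j_1}(E_0),g_{j_1+1}(E_0),\ldots$ with $J$ large. We find $j$ and $x$ such that $g_j(E_0)$ and $g_{j+1}(E_0)$ move $x$ strictly in the same direction. This remains true for $E$ near $E_0$. By Lemma \ref{oneside}, either $N\geq\ell$ near $E_0$ or $N\leq\ell$ near $E_0$. As $N$ is nondecreasing, it equals $\ell$ on a one-sided neighbourhood of $E_0$. Together with Lemma \ref{nonzero}, this proves the theorem.\hfill$\Box$\\[0.3cm]
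{\it Remarks.} (1) Closed labels do occur. In a Sturmian sequence replace $1$ by the block $(0,0)$ and $0$ by the block $(\lambda)$, where $0<\lambda<2$. The labels lie in $(\ZZ+\alpha\ZZ)/(1+\alpha)$ and exhaust its part in $(0,1)$. At $E=0$ the two lifts are simultaneously conjugate to the translations by $1$ and by $\rho=\pi^{-1}\arccos(\lambda/2)$. The first lift is strictly increasing in $E$ at every point. Hence $N$ takes the value $(\alpha+(1-\alpha)\rho)/(1+\alpha)$ only at $E=0$. This value is a label for a dense set of $\lambda$.

(2) The proof uses only that the lifts are continuous in $E$ and that their rotation number is monotone. It applies equally to Jacobi matrices and to continuum Schr\"odinger operators built from two pieces along a Sturmian sequence. There, too, a label can be closed only at a zero of the invariant.\\[0.3cm]
{\it Proof of Theorem \ref{size}.} Constants now depend on $\alpha$ and $\lambda$. The label $\ell=m\alpha-\lfloor m\alpha\rfloor$ is the mean of the weight that assigns $m-\lfloor m\alpha\rfloor$ to the letter $1$ and $-\lfloor m\alpha\rfloor$ to the letter $0$. Define $g_j$ by (\ref{twist}) for all $j\geq0$. Let $E_0$ be the left endpoint of $N^{-1}(\ell)$, so that $E_0\in\Sigma$.

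At $E_0$ we have $t\leq C|m|$ and $I=\min\{1,\lambda^2\}$. So Proposition \ref{key} applies with some $J\leq2\log_2|m|+C$. By bounded density,
$$|s_{J+1}|\leq\prod_{j\leq J+1}(a_j+1)\leq e^{C(J+1)}\leq C|m|^{C}.$$
By Proposition \ref{poly}, we can choose $Q\leq C|m|^C$ that bounds $|s_{J+1}|$, the numbers $a_1,\ldots,a_{J+1}$, and $\|M(E_0,w)\|$ for all subwords $w$ of the potentials with $|w|\leq|s_{J+1}|$.

For such $w$, expanding the product in powers of $E-E_0$ gives
$$\|M(E,w)\|\leq Qe^{Q|w||E-E_0|}\leq eQ\qquad(|E-E_0|\leq Q^{-2}).$$
In this range, (\ref{gamma}) and the chain rule yield $|\partial_Eg_j(E)(x)|\leq3Q^3$ for $j\leq J+1$. Hence the common direction provided by Proposition \ref{key} persists for
$$|E-E_0|\leq\delta:=\epsilon/(3Q^3)=cIQ^{-9}/3 .$$
It cannot be the forward direction, since Lemma \ref{oneside} would then give $N\geq\ell$ to the left of $E_0$. So $N\leq\ell$ on $[E_0,E_0+\delta]$, and the gap has length at least $\delta$.\hfill$\Box$

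\section{Closed gaps}\label{closedgaps}
We return to a general $\Omega$. Let $E\notin\Sigma$. By Johnson's theorem \cite{j}, the solution of $H_\omega u=Eu$ that decays at $-\infty$ defines a line $\RR\,(u(1),u(0))$ which is continuous in $\omega$. This line depends only on the values $V_\omega(n)$ with $n\leq0$. Since $\Omega$ is totally disconnected, it has a continuous lift $x:\Omega\to\RR$. Then
$$c_E(\omega)=\gamma(E-V_\omega(1))\big(x(\omega)\big)-x(T\omega)$$
belongs to $C(\Omega,\ZZ)$. Summing along an orbit and using Proposition \ref{osc}, we obtain
\begin{equation}\label{count}
\sum_{i=0}^{n-1}c_E(T^i\omega)=N\big(E,V_\omega(1)\ldots V_\omega(n)\big)+O_E(1),\qquad\int c_E\,d\mu=N(E).
\end{equation}
We shall show that the functions $c_E$ obey bounds that do not depend on $E$.

If $\omega,\omega'\in\Omega$ differ at finitely many sites, define
$$\Delta(c)=\sum_{n\in\ZZ}\big(c(T^n\omega)-c(T^n\omega')\big),\qquad c\in C(\Omega,\ZZ).$$
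The sum has finitely many nonzero terms. The functional $\Delta$ is additive, and it vanishes on constants and on functions $h\circ T-h$.

\begin{lemma}\label{shift}
If $V_\omega$ and $V_{\omega'}$ differ at $r$ sites, then $|\Delta(c_E)|\leq r$ for all $E\notin\Sigma$. If moreover $V_\omega\geq V_{\omega'}$, then $\Delta(c_E)\leq0$.
\end{lemma}
{\it Proof.} As $n\to-\infty$, the difference $x(T^n\omega)-x(T^n\omega')$ tends to zero and is eventually an integer. So we can choose $n_0$ to the left of the $r$ sites such that this difference, as well as the $n$th term of $\Delta(c_E)$, vanishes for $n\leq n_0$. Put
$$y_n=x(T^n\omega)+\sum_{i=n_0}^{n-1}c_E(T^i\omega)\qquad(n\geq n_0),$$
and define $y_n'$ from $\omega'$ in the same way. Then $y_{n_0}=y'_{n_0}$ and $y_{n+1}=\gamma(E-V_\omega(n+1))(y_n)$, and likewise for $y'_n$.

Suppose that $y_n-y_n'$ lies in an interval $[a,b]$ with integer endpoints. At a site where the potentials agree, it stays in $[a,b]$. At any other site it stays in $[a-1,b+1]$ by (\ref{gamma}), and in $[a-1,b]$ if $V_\omega\geq V_{\omega'}$. Since $y_n-y_n'\to\Delta(c_E)$ as $n\to\infty$, the lemma follows.\hfill$\Box$\\[0.3cm]
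{\it Proof of Theorem \ref{char}.} Theorem \ref{open} shows that (iii) implies (ii). Taking $f$ to be an injective function of one letter, we see that (ii) implies (i).

Assume (i), and form $\Delta$ from the pair in (A). By (B), $\Delta(c)$ depends only on the mean of $c$. Suppose that $\Delta(c)\neq0$ for some $c$, with mean $\ell_0$. Then $\ell_0$ is irrational, since $\Delta$ vanishes on constants. If the label $j\ell_0\bmod1$ is open and $E$ lies in its gap, then $\Delta(c_E)=j\Delta(c)$. By Lemma \ref{shift} this can happen for only finitely many $j$, contrary to (i).

Thus $\Delta=0$. In other words, passing from $\omega$ to $\omega'$ creates as many occurrences of each word as it destroys. Barbieri, Labb\'e and Starosta \cite[Theorem C]{bls} proved that a recurrent sequence belonging to such an indistinguishable pair is a shift of the image of a Sturmian sequence under a non-erasing morphism. By minimality, $\Omega$ is quasi-Sturmian.\hfill$\Box$\\[0.3cm]
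{\it Proof of Theorem \ref{circ}.} If $\beta\in\ZZ+\alpha\ZZ$, the potentials come from a locally constant function on the Sturmian subshift and are not periodic. So Theorem \ref{open} applies.

Otherwise, let $\omega$ and $\omega'$ be the limits of the codings as $\theta\uparrow\beta$ and as $\theta\downarrow\beta$. Their potentials differ at one site, and $V_\omega\geq V_{\omega'}$. Each $c\in C(\Omega,\ZZ)$ is an integer step function on the circle, with jumps on the orbits of $0$ and $\beta$. Summation by parts gives
$$\int c\,d\mu\equiv\sum_{y}\big(c(y-)-c(y+)\big)\,y\equiv\Delta(c)\,\beta\pmod{\ZZ+\alpha\ZZ},$$
where $y$ runs over the jumps. By Lemma \ref{shift}, $\Delta(c_E)\in\{0,-1\}$ for every $E\notin\Sigma$. The claim now follows from (\ref{count}).\hfill$\Box$\\[0.3cm]
{\it Proof of Theorem \ref{expand}{\rm (a)}.} Let $\sigma$ be the substitution, and let $M_{ab}$ count the letters $a$ in $\sigma(b)$. The frequency $\phi_w$ of each word $w$ lies in $\QQ(\vartheta)$, and the letter frequencies satisfy $\sum_bM_{ab}\phi_b=\vartheta\phi_a$ \cite{q}. Write $\vartheta'=\iota(\vartheta)$.

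Fix an occurrence of $\sigma^n(b)$, and let $v_n(b,E)$ be $N(E,\cdot)$ evaluated on the word of values of $f$ along it. Another occurrence changes only a bounded number of these values. Proposition \ref{osc} therefore gives
$$v_{n+1}(b,E)=\sum_aM_{ab}\,v_n(a,E)+O(1),$$
uniformly in $n$ and $E$. Define
$$\Phi_n(E)=(\vartheta')^{-n}\sum_b\iota(\phi_b)\,v_n(b,E).$$
Since $\sum_bM_{ab}\,\iota(\phi_b)=\vartheta'\iota(\phi_a)$, we have $\Phi_{n+1}-\Phi_n=O(|\vartheta'|^{-n})$. So $\Phi_n$ converges uniformly to a function $\Phi$. The eigenvalues of a Jacobi matrix are simple, so the jumps of $\Phi_n$ are $O(|\vartheta'|^{-n})$. Hence $\Phi$ is continuous.

Now let $E\notin\Sigma$. For large $n$ and each word $w=w_1w_2w_3$ of $\Omega$, the sum of $c_E$ over the middle block of $\sigma^n(w)$ is an integer $c_n(w)$ that does not depend on the occurrence. By (\ref{count}), $c_n(w)=v_n(w_2,E)+O_E(1)$. Averaging $c_E$ along the image of a long word under $\sigma^n$, we get the exact identity
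$$N(E)=\vartheta^{-n}\sum_{|w|=3}\phi_w\,c_n(w).$$
Apply $\iota$ and use $\sum_{w_2=b}\phi_w=\phi_b$. This yields $\iota(N(E))=\Phi_n(E)+O_E(|\vartheta'|^{-n})$, and hence $\iota(N(E))=\Phi(E)$. In particular $\Phi$ is constant on the fibres of $N$. So $\Phi=\Psi\circ N$ with $\Psi$ continuous on $[0,1]$, and $\iota(\ell)=\Psi(\ell)$ for every open label.

Finally, fix a letter $b$. By recognizability \cite{mos}, $\vartheta^{-n}\phi_b$ is the measure of a clopen set, so its integer multiples belong to $\cF$. Such a multiple $\ell$ satisfies
$$|\iota(\ell)|=|\ell|\,(\vartheta/|\vartheta'|)^n\,|\iota(\phi_b)|/\phi_b .$$
Since $|\vartheta'|<\vartheta$, every subinterval of $(0,1)$ contains labels with $|\iota(\ell)|>\max|\Psi|$. These are closed.\hfill$\Box$\\[0.3cm]
For part (b) we use the towers of the Rauzy--Veech--Zorich induction. Normalize the total length to be one. At level $n$ there are $d$ towers, whose bases have lengths $p^{(n)}\in\RR^d$, with $p^{(0)}=p$. Let $B_n(a,b)$ be the number of passages of tower $a$ of level $n+1$ through tower $b$ of level $n$. For $\xi\in\RR^d$ put $\xi^{(0)}=\xi$ and $\xi^{(n+1)}=(B_n^{\rm t})^{-1}\xi^{(n)}$. This is consistent with the notation $p^{(n)}$.

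\begin{prop}\label{kz}{\rm \cite{for,via,zor}}
For almost every $p$ the following hold. The coding is strictly ergodic, and the entries of $p$ are rationally independent. Each locally constant function is constant on the floors of all towers of sufficiently high level. We have $B_n\in{\rm GL}(d,\ZZ)$ and $\log\|B_n\|=o(n)$. There is a $g$-dimensional subspace ${\cal E}\subset\RR^d$, containing $p$, such that $\xi^{(n)}$ decays exponentially for all $\xi\in{\cal E}$.
\end{prop}
The last assertion is Forni's theorem that the Zorich cocycle has $g$ positive and $g$ negative exponents.\\[0.3cm]
{\it Proof of Theorem \ref{expand}{\rm (b)}.} For $n$ at least some $n_0$, let $v_n(E)\in\ZZ^d$ list the eigenvalue counts $N(E,\cdot)$ of the words of values of $f$ along the $d$ towers. By Proposition \ref{osc}, $|v_{n+1}-B_nv_n|\leq C\|B_n\|$. For a unit vector $\xi\in{\cal E}$,
$$\big|\langle v_{n+1},\xi^{(n+1)}\rangle-\langle v_n,\xi^{(n)}\rangle\big|=\big|\langle v_{n+1}-B_nv_n,\xi^{(n+1)}\rangle\big|\leq C\|B_n\|\,|\xi^{(n+1)}| .$$
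The right side is summable. As $v_{n_0}$ is bounded in $E$, there is a $C_f$ with $|\langle v_n(E),\xi^{(n)}\rangle|\leq C_f$ for all $n\geq n_0$, all $E$ and all unit vectors $\xi\in{\cal E}$.

Let $E\notin\Sigma$. For large $n$, the sums of $c_E$ along the towers form a vector $c_n\in\ZZ^d$, and $c_{n+1}=B_nc_n$. Thus $k=(B_{n-1}\cdots B_0)^{-1}c_n\in\ZZ^d$ does not depend on $n$, and
$$N(E)=\langle c_n,p^{(n)}\rangle=\langle k,p\rangle .$$
By (\ref{count}), $c_n=v_n(E)+O_E(1)$. Hence, for unit vectors $\xi\in{\cal E}$,
$$|\langle k,\xi\rangle|=\lim_n|\langle c_n,\xi^{(n)}\rangle|\leq C_f .$$

A label determines its vector $k$, by rational independence. So the vectors of open labels lie within distance $C_f$ of the $(d-g)$-dimensional space ${\cal E}^\perp$, and $O(R^{d-g})$ of them satisfy $|k|\leq R$. On the other hand, let $U$ be any subinterval of $(0,1)$. Since the entries of $p$ are rationally independent, at least a constant multiple of $R^{d-1}$ vectors with $|k|\leq R$ satisfy $\langle k,p\rangle\in U$, and $O(R^{d-1})$ satisfy $\langle k,p\rangle\in(0,1)$. As $g\geq2$, the interval $U$ contains closed labels.\hfill$\Box$

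\end{document}
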